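\documentclass[11pt]{amsart}
\usepackage[top=2.8cm, bottom=2.8cm, left=2.4cm, right=2.4cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\CC{\mathbf{C}}
\def\QQ{\mathbf{Q}}
\def\ZZ{\mathbf{Z}}
\def\FF{\mathbf{F}}
\def\PP{\mathbf{P}}
\def\calC{\mathcal{C}}
\def\calD{\mathcal{D}}
\def\calE{\mathcal{E}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}
\def\calV{\mathcal{V}}
\def\rmH{\mathrm{H}}
\def\CH{\mathrm{CH}}
\def\Griff{\mathrm{Griff}}
\def\Conj{\mathrm{Conj}}
\def\Sp{\mathrm{Sp}}
\def\GL{\mathrm{GL}}

\begin{document}

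\title[Griffiths groups in one-parameter families]{Griffiths' theorem holds for all but finitely many members of a Lefschetz pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Griffiths proved that a cycle with non-zero primitive class on a variety of even dimension has infinite order modulo algebraic equivalence on all but countably many members of a Lefschetz pencil, provided the vanishing cohomology has Hodge level greater than one. We prove that there are only finitely many exceptions. The proof studies the Abel--Jacobi class at a single large prime. We obtain the same finiteness for the Ceresa and Gross--Schoen cycles in one-parameter families of curves with big monodromy and non-zero Ceresa class.
\end{abstract}

\subjclass[2020]{Primary 14C25, 14F30, 14D07}
\maketitle
\tableofcontents

\section{Introduction}
Let $Y$ be a smooth connected complex projective variety of dimension $2r$. Let $(X_s)$ be a Lefschetz pencil of hyperplane sections of $Y$, with smooth members parametrized by $S\subset\PP^1$. Let $\gamma\in\CH^r(Y)_\QQ$ be a cycle whose cohomology class is primitive and non-zero. Its restriction to $X_s$ is homologically trivial. It therefore defines an element of the \emph{Griffiths group} $\Griff^r(X_s)_\QQ$ of homologically trivial cycles modulo algebraic equivalence. We make the following assumption.
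\begin{equation*}\tag{Lev}
\text{\emph{The vanishing cohomology of $X_s$ is not contained in $\rmH^{r,r-1}\oplus\rmH^{r-1,r}$.}}
\end{equation*}
The theorem of Griffiths \cite{Gr}, \cite[XX]{Ka}, which first separated homological from algebraic equivalence, says that the set
\begin{equation*}
\Sigma=\{s\in S(\CC):\ \gamma|_{X_s}=0\text{ in }\Griff^r(X_s)_\QQ\}
\end{equation*}
is countable. If the data are defined over a number field, this says nothing about the members defined over $\overline\QQ$.

Cycles over $\overline\QQ$ have been treated in special cases, for instance in \cite{Har}, \cite{Bl}, \cite{BST} and \cite{BDP}. For an arbitrary pencil, the strongest earlier statement that we know follows from the open image theorem of Cadoret and Tamagawa \cite{CT}: the set $\Sigma$ has finitely many points of each given degree over the field of definition. The philosophy of unlikely intersections \cite{Kl} suggests that the degree should play no role.

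\begin{que}\label{question}
Is the set $\Sigma$ finite?
\end{que}

For sections of abelian schemes, the analogous question on torsion values is the relative Manin--Mumford problem of Masser and Zannier \cite{MZ}. Question \ref{question} has two additional difficulties. The intermediate Jacobians are not algebraic. Moreover an algebraically trivial cycle need not have torsion Abel--Jacobi invariant, because the algebraic part of the intermediate Jacobian can jump, and the set of members where it jumps is not known to be finite.

\subsection{Main results}
We answer Question \ref{question} with no further hypothesis.

\begin{thm}\label{thm-pencil}
Assume \textup{(Lev)}. Then $\gamma|_{X_s}$ is non-zero in $\Griff^r(X_s)_\QQ$ for all but finitely many $s\in S(\CC)$.
\end{thm}

For example, let $Y$ be a smooth quintic fourfold containing a plane $P$, and let $\eta$ be the hyperplane class. The quintic threefold $X_s$ contains the line $\ell_s=P\cap X_s$. Outside a finite set of $s$, no non-zero multiple of $5\ell_s-\eta^2$ is algebraically equivalent to zero.

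Theorem \ref{thm-pencil} is a case of a result on general families. Let $f\colon X\to S$ be a smooth projective morphism with connected fibres to a smooth connected complex curve. Let $\zeta\in\CH^r(X)_\QQ$ be homologically trivial on the fibres. A \emph{geometric quotient} of $R^{2r-1}f_*\QQ(r)$ is the cokernel $V$ of a map
\begin{equation*}
R^{2j-1}f'_*\QQ(j)\longrightarrow R^{2r-1}f_*\QQ(r)
\end{equation*}
induced by an algebraic correspondence over $S$, where $f'\colon X'\to S$ is smooth and projective. It is a polarizable variation of Hodge structure of weight $-1$. The Leray spectral sequence attaches to $\zeta$ a class $[\zeta]\in\rmH^1(S,V)$.

\begin{thm}\label{thm-general}
Let $V$ be a geometric quotient of $R^{2r-1}f_*\QQ(r)$. Assume that
\begin{enumerate}
\item the monodromy of $V$ is Zariski dense in the symplectic group of a polarization;
\item $V$ is not of Hodge type $\{(-1,0),(0,-1)\}$;
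\item $[\zeta]\neq0$ in $\rmH^1(S,V)$.
\end{enumerate}
Then $\zeta|_{X_s}$ is non-zero in $\Griff^r(X_s)_\QQ$ for all but finitely many $s\in S(\CC)$.
\end{thm}

\subsection{The Ceresa and Gross--Schoen cycles}
Let $(C_s)_{s\in S}$ be a smooth projective family of curves of genus $g\geq3$. The Ceresa cycle $C_s-C_s^-$ on the Jacobian \cite{Ce} has infinite order modulo algebraic equivalence if and only if the Gross--Schoen diagonal cycle on $C_s^3$ does \cite{GS}, \cite[Theorem 1.5.5]{Zh}. The Ceresa cycles define a class in $\rmH^1(S,V)$, independent of base points, where $V=(\wedge^3\rmH_1)(-1)/\rmH_1$.

\begin{thm}\label{thm-ceresa}
Assume that the monodromy on $\rmH_1(C_s)$ is Zariski dense in $\Sp_{2g}$ and that the Ceresa class in $\rmH^1(S,V)$ is non-zero. Then for all but finitely many $s\in S(\CC)$, the Ceresa and Gross--Schoen cycles of $C_s$ have infinite order modulo algebraic equivalence.
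\end{thm}

Both hypotheses hold if the image of $\pi_1(S)$ has finite index in the mapping class group \cite{Ha}. This is the case for a Lefschetz pencil of plane quartics.

Gao--Zhang \cite{GZ} and Kerr--Tayou \cite{KT} control the positive-dimensional components of the locus where these cycles are torsion in the Chow group, and \cite{GZ} proves a Northcott property for their heights. Modulo algebraic equivalence, Shnidman and Sweeting \cite{SS1}, \cite{SS2} use primes of bad reduction. They prove non-vanishing for a positive proportion of the plane curves of degree $d\geq4$ over a fixed number field, and for a density one set in a pencil of quartics with extra automorphisms. That pencil has smaller monodromy and is not covered by Theorem \ref{thm-ceresa}.

\subsection{The method}
We identify $\CC$ with $\overline\QQ_p$ for one large prime $p$. On each residue disc of a compactification of $S$, the $p$-adic Abel--Jacobi invariant modulo $F^{-1}$ is a non-zero analytic function vanishing on $\Sigma$. This way of detecting the Griffiths group is used in \cite{BDP}. It shows only that $\Sigma$ is finite in each smaller closed disc. There are infinitely many residue discs, and the function can have infinitely many zeros in each.

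Our main step, Theorem \ref{thm-local}, confines $\Sigma$ to finitely many closed discs. A point of $\Sigma$ gives a Frobenius stable subspace in special position with respect to the Hodge filtration. If such points approach the boundary of a disc, or occupy infinitely many discs, then the period matrix modulo $p$ satisfies an algebraic relation of bounded degree to high order. Letting $p$ tend to infinity contradicts the monodromy hypothesis.

The two halves of this argument are modelled on $p$-adic proofs of the Manin--Mumford conjecture: Coleman's study of ramified torsion points \cite{Co}, and the reduction modulo $p^2$ of Raynaud \cite{Ra} and Buium \cite{Bu}. The use of $p$-adic periods to control special fibres also appears in \cite{MP} and \cite{LV}. Our proof is not effective. It uses that the cycle is algebraically trivial, so it does not prove finiteness for the torsion locus of the complex normal function.

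\subsection{Notations and conventions}
For a prime $p$ we put $\FF=\overline\FF_p$, $W=W(\FF)$ and $K_0=W[1/p]$, with Frobenius $\sigma$. The valuation $v$ on $\overline K_0$ satisfies $v(p)=1$. The valuation of a vector or a matrix is the minimum of those of its entries. A vector of valuation $0$ is \emph{primitive}. A bar over a vector or a matrix denotes reduction modulo $p$. In characteristic $p$, the exponent $(p)$ means that every entry is raised to the $p$-th power. The de Rham realization of $\QQ(1)$ has its filtration jump in degree $-1$.

\section{Review of Fontaine--Laffaille modules on curves}
\subsection{Filtered connections}\label{charts}
Let $A\subset\CC$ be a finitely generated ring. Let $\calC$ be a smooth projective curve over $A$ with geometrically connected fibres, and let $\calD\subset\calC$ be a disjoint union of sections. A \emph{filtered connection} is a vector bundle $\calE$ on $\calC$ equipped with
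\begin{itemize}
\item a connection $\nabla$ with logarithmic poles and nilpotent residues along $\calD$;
\item a finite decreasing filtration $F^\bullet$ by subbundles, satisfying Griffiths transversality.
\end{itemize}
Its \emph{monodromy group} is the Zariski closure of the monodromy over $\CC$.

After inverting an element of $A$, we fix a finite cover of $\calC$ by \emph{charts}. A chart is an affine open set with an \'etale coordinate $x$ and a basis of $\calE$ adapted to $F^\bullet$. It is either disjoint from $\calD$ or meets $\calD$ in a single section, defined by $x=0$. We arrange that the charts of the first kind cover $\calC-\calD$, and we always use them at points of $\calC-\calD$. In a chart, sections are column vectors, each coordinate has a degree, and $F^j$ is the coordinate subspace of degrees $\geq j$. We fix $h\geq1$ such that the degrees of all exterior powers of $\calE$ lie in $[-h,h]$.

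At a point $z$ put $t=x-x(z)$, write $\nabla_{t\partial_t}=t\partial_t+B(t)$, and put $N=B(0)$. Thus $N$ is nilpotent, and $N=0$ if $z\notin\calD$. The \emph{period matrix} at $z$ is the solution $U=\sum U_nt^n$ of
\begin{equation}\label{eq-U}
t\partial_tU+BU=UN,\qquad U_0=1.
\end{equation}
This equation expresses $(n+\mathrm{ad}\,N)U_n$ in terms of the earlier coefficients. So there is a unique solution over a $\QQ$-algebra, and a unique solution modulo $t^p$ over a $\ZZ_{(p)}$-algebra. We use the same letter for a matrix and for its action on an exterior power.

\subsection{Frobenius structures}\label{frob}
By Cassels' theorem \cite{Ca}, a finitely generated field of characteristic $0$ embeds in $\QQ_p$ for infinitely many $p$ in such a way that finitely many given non-zero elements become units. As $A$ is countable, we can fix embeddings
\begin{equation*}
\iota_m\colon A\hookrightarrow\ZZ_{p_m}\qquad(m\geq1),\qquad p_m\to\infty,
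\end{equation*}
such that each non-zero element of $A$ maps to a unit for $m\gg0$. We write $p=p_m$ and usually suppress $m$.

\begin{definition}
A \emph{Fontaine--Laffaille structure} on $\calE$ at $m$ consists of horizontal isomorphisms $\Phi\colon\sigma^*\calE[1/p]\to\calE[1/p]$, one for each local Frobenius lift $\sigma$ on the $p$-adic completion of $(\calC,\calD)$, related by Taylor's formula. We require that in a chart
\begin{equation*}
\Phi=Q\Delta,
\end{equation*}
where $\Delta$ multiplies the coordinates of degree $j$ by $p^j$, and $Q$ and $Q^{-1}$ are integral. We call $\calE$ a \emph{Fontaine--Laffaille system} if it is given such a structure for all $m\gg0$.
\end{definition}

These structures pass to duals, Tate twists and exterior powers. In a strict exact sequence compatible with $\Phi$, the matrix $Q$ is block triangular in a suitable basis. So they also pass to the outer terms of such a sequence.

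Let $z\in\calC(\FF)$ and put $t=x-[x(z)]$, where the brackets denote the Teichm\"uller lift. The residue disc of $z$ is $\{v(t)>0\}$. On $W[[t]]$ we use the lift $\sigma(t)=t^p$. Let $D_z$ be the fibre of $\calE[1/p]$ at $t=0$. It is an isocrystal over $K_0$ with Frobenius $\varphi=\Phi(0)\sigma$. For $z\notin\calD$, the matrix $U$ identifies $D_z$ with the space of horizontal sections on the disc, and $\varphi$ is independent of the lift.

\begin{lemma}\label{lem-U}
The following statements hold for $\calE$ and its exterior powers.
\begin{enumerate}
\item $U(t)\Phi(0)=Q(t)\,\Delta\,U^\sigma(t^p)$.
\item $Q(t)\equiv U(t)Q(0)$ modulo $t^p$.
\item $v(U_n)\geq-2h\lfloor\log_pn\rfloor\geq-2hn/p$ for $n\geq1$. In particular $U$ converges on the residue disc.
\end{enumerate}
\end{lemma}
\begin{proof}
Horizontality of $\Phi$ reads
\begin{equation}\label{eq-hor}
t\partial_tQ+BQ=Q\cdot p\Delta B^\sigma(t^p)\Delta^{-1}.
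\end{equation}
It follows that $Q\Delta U^\sigma(t^p)\Phi(0)^{-1}$ solves \eqref{eq-U}, which gives (1). The last factor in \eqref{eq-hor} is integral by Griffiths transversality, and is constant modulo $t^p$. So $Q(t)Q(0)^{-1}$ solves \eqref{eq-U} modulo $t^p$, which gives (2). The $U_n$ with $n<p$ are integral, and conjugation by $\Delta$ lowers valuations by at most $2h$. So (3) follows from (1) by induction.
\end{proof}

\subsection{The conjugate filtration}
Let $\Conj_j\subset\calE/p$ be the span of the columns of $\bar Q$ of degree $\leq j$. It is the reduction of $\calE\cap p^{-j}\Phi(\sigma^*\calE)$, so it is independent of the chart and the lift. The \emph{Hasse invariants} of $\calE$ are the determinants of the maps
\begin{equation*}
\Conj_{j-1}\longrightarrow(\calE/p)/F^j.
\end{equation*}
The \emph{ordinary locus} is the open set where none of them vanishes. There the two filtrations are opposite, on $\calE/p$ and hence on its exterior powers.

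In a chart disjoint from $\calD$, write $\nabla_{\partial_x}=\partial_x+B_0$, and let $\theta$ be the part of $\bar B_0$ that lowers the degree by one. For the lift $\sigma(x)=x^p$, the analogue of \eqref{eq-hor} gives
\begin{equation}\label{eq-cartier}
\bar Q^{-1}\circ\nabla_{\partial_x}\circ\bar Q=\partial_x+x^{p-1}\theta^{(p)}.
\end{equation}

\begin{definition}
A Fontaine--Laffaille system has \emph{bounded Hasse invariants} if there is an integer $a$ such that, for $m\gg0$, all its Hasse invariants vanish to order at most $a$ at every point of $\calC(\FF)$.
\end{definition}

\begin{lemma}\label{lem-hasse-ops}
This property is preserved by Tate twists and exterior powers. In a strict exact sequence of Fontaine--Laffaille systems, it holds for the middle term if and only if it holds for both outer terms.
\end{lemma}
\begin{proof}
Twists only renumber the Hasse invariants, and these are multiplicative in exact sequences. For exterior powers, write $\bar Q=Q_1Q_2$ at the generic point. Here $Q_1$ preserves $F^\bullet$ and is the identity on its graded pieces, while $Q_2$ preserves the opposite coordinate flag. The $j$-th Hasse invariant is the product of the determinants of $Q_2$ on the graded pieces of degree $<j$. Hence the Hasse invariants of $\wedge^q\calE$ are Laurent monomials in those of $\calE$, with exponents independent of $m$.
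\end{proof}

\section{Transcendence of periods in large characteristic}
\subsection{The period matrix is generic}
Let $k$ be an algebraically closed field with an embedding $A\hookrightarrow k$. Let $z\in\calC(k)$, and let $U$ be the period matrix at $z$.

\begin{lemma}\label{lem-generic}
Assume that the monodromy group of $\calE$ is connected and perfect. Then $U$ is a generic point, over $k(\calC)$, of a right torsor under the differential Galois group $G\subset\GL(\calE_z)$. The group $G$ with this representation is isomorphic to the monodromy group after extension of scalars.
\end{lemma}
\begin{proof}
The last statement is Schlesinger's density theorem, together with the invariance of the Galois group under extension of algebraically closed fields of constants; see \cite{vdPS}. Adjoin to $k((t))$ an indeterminate $\ell$ with $t\partial_t\ell=1$. Then $\widetilde U=U\exp(-N\ell)$ is a fundamental matrix. By Picard--Vessiot theory it is a generic point of a $G$-torsor over $k(\calC)$. The automorphisms $\ell\mapsto\ell+c$ show that $N\in\mathrm{Lie}\,G$.

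If $\ell$ were algebraic over $k(\calC)(\widetilde U)$, taking a trace would show that it lies in this field. Then $G$ would have the quotient $\mathbf G_a$, which is excluded. So $\widetilde U$ remains generic over $k(\calC)(\ell)$, and hence so is its translate $U=\widetilde U\exp(N\ell)$.
\end{proof}

We will pass from large characteristic to characteristic $0$ as follows. Suppose that points $z_m\in\calC(\overline\FF_{p_m})$ are given for infinitely many $m$. Choose a non-principal ultrafilter on this set of indices, and let $k$ be the ultraproduct of the fields $\overline\FF_{p_m}$. It is algebraically closed, and $A\to k$ is injective by our choice of the $\iota_m$. Any choice among finitely many possibilities, such as that of a chart, may be assumed independent of $m$. The $z_m$ define a point $z\in\calC(k)$. By uniqueness in \eqref{eq-U}, each coefficient of the period matrix at $z$ is represented by the corresponding coefficients at the $z_m$. We call this \emph{passing to the limit}.

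\begin{proposition}\label{prop-hasse}
Let $\calH$ be a Fontaine--Laffaille system with a perfect horizontal alternating form $\psi$. Assume that $(F^j)^\perp=F^{w+1-j}$ for some $w$ and all $j$, and that the monodromy group is $\Sp(\psi)$. Then $\calH$ has bounded Hasse invariants.
\end{proposition}
\begin{proof}
Transporting $\sigma^*\psi$ by $\Phi$ gives a horizontal alternating form independent of the lift. It is algebraic by rigid GAGA, so it is a multiple of $\psi$. Thus ${}^t\Phi\psi\Phi=c\,\psi^\sigma$ for a constant $c$, and determinants give $v(c)=w$. The identity ${}^tQ\psi Q=c\,\Delta^{-1}\psi^\sigma\Delta^{-1}$ shows that $\Conj_j\perp\Conj_{j'}$ when $j+j'<w$. By dimensions, $\Conj_\bullet$ is a self-dual flag.

Suppose that the orders of vanishing at points $z_m$ tend to infinity along a subsequence, and pass to the limit. By Lemma \ref{lem-U}(2), we obtain a self-dual flag in $\calH_z$, defined over $k$, whose image under $U$ is not opposite to $F^\bullet$. But $U$ is a generic isometry by Lemma \ref{lem-generic}. The symplectic group acts transitively on self-dual flags of given type, and some flag of this type is opposite to $F^\bullet$. This is a contradiction.
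\end{proof}

\subsection{Conditions of codimension two}
From now until the end of \S\ref{sec-special} we make the following assumption.

\begin{assumption}\label{assump}
The Fontaine--Laffaille system $\calE$ is a strict extension $0\to\calV\to\calE\to\calO_\calC\to0$, with $\calO_\calC$ in degree $0$, such that
\begin{enumerate}
\item the monodromy group is $G=V\rtimes G_0$, where $V$ is a fibre of $\calV$ and $G_0\subset\GL(V)$ is the image of a fundamental representation of a simply connected semisimple group;
\item $F^{-1}\calV$ has corank at least $1$ in $\calV$, and $F^0\calV$ has corank at least $2$;
\item $\calE$ has bounded Hasse invariants.
\end{enumerate}
\end{assumption}

We put $i(1)=0$, and $i(q)=-1$ for $q\geq2$.

\begin{lemma}\label{lem-codim}
Over an algebraically closed field of characteristic $0$, let $E\supset V$ be the given representation of $G$. Let $M,F\subset E$ be subspaces with $\dim M\cdot\dim V/(F\cap V)\geq2$. Then $\{g\in G:gM\subset F\}$ has codimension at least $2$ in $G$.
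\end{lemma}
\begin{proof}
Suppose that $M\not\subset V$, and take $e\in M-V$. On each fibre of $G\to G_0$, the condition $ge\in F$ has codimension at least $\dim V/(F\cap V)$. If this number is $1$, then $M\cap V\neq0$. In that case $g(M\cap V)\subset F$ is a further non-trivial condition on $G_0$, because $V$ is irreducible.

Suppose that $M\subset V$. Our condition forces the vanishing of two linearly independent matrix coefficients of $V$ on the simply connected cover $\widetilde G_0$. The ring $\calO(\widetilde G_0)$ is factorial \cite{Po} and its units are constant. So it suffices to show that a non-zero matrix coefficient $f$ of $V$ is irreducible.

For a non-zero function $f_1$ and a dominant cocharacter $\nu$, let $\deg_\nu f_1$ be the highest power of $u$ in $f_1(g\nu(u)g')$ for generic $g,g'$. It is additive on products. It equals the maximum of $\langle\chi,\nu\rangle$ over the highest weights $\chi$ in the Peter--Weyl decomposition of $f_1$, so it is convex in $\nu$. For $f$ it is linear. If $f=f_1f_2$, both degree functions are therefore linear, and they are given by dominant weights whose sum is the highest weight of $V$. This weight is fundamental, so one summand is $0$, and the corresponding factor is constant.
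\end{proof}

\begin{proposition}\label{prop-trans}
Fix $q\geq1$ and $n_0\geq1$. The following data cannot exist for infinitely many $m$, with $n_m\to\infty$:
\begin{itemize}
\item a point $z\in\calC(\FF)$ and an integer $n_m\leq p$;
\item a valuation ring $O$ which is a $W$-algebra, and a non-zero non-unit $\tau\in O$ with $p\in\tau^{n_m}O$;
\item a decomposable vector $w\in\wedge^q\calE_z\otimes_\FF O/\tau^{n_m}$, with one coordinate equal to $1$,
\end{itemize}
such that any two coordinates of $w$ satisfy a non-zero polynomial over $\FF$ of degree at most $n_0$, and
\begin{equation*}
U(\tau)w\in\wedge^qF^{i(q)}\pmod{\tau^{n_m}}.
\end{equation*}
Here $U$ is the period matrix over $\FF$, taken modulo $t^p$.
\end{proposition}
\begin{proof}
Pass to the limit. The ultraproduct of the rings $O$ is a valuation ring. Its $\tau$-adic completion is again a valuation ring, and contains $k[[t]]$ through $t\mapsto\tau$. Let $K$ be an algebraic closure of its fraction field. The limit of the $w$ is the Pl\"ucker vector of a $q$-dimensional subspace $M\subset\calE_z\otimes K$ with $UM\subset F^{i(q)}$. Any two of its coordinates are algebraically dependent over $k$. Hence the field of definition $k(M)$ has transcendence degree at most $1$ over $k$.

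Let $\Omega\subset K$ be the algebraic closure of $k(\calC)$. By Lemma \ref{lem-generic} we can write $U=U'g$, where $U'$ is defined over $\Omega$ and carries $\calV_z$ to $\calV$, and $g\in G(K)$ is generic over $\Omega$. Then $g$ has transcendence degree at least $\dim G-1$ over $\Omega(M)$. On the other hand $gM\subset U'^{-1}F^{i(q)}$. By Assumption \ref{assump}(2) and Lemma \ref{lem-codim}, this transcendence degree is at most $\dim G-2$.
\end{proof}

\section{Special points on the $p$-adic curve}\label{sec-special}
\subsection{The local theorem}
For a subspace $M\subset D_z$ and $\tau\in\overline K_0$ with $v(\tau)>0$, put $M(\tau)=U(\tau)(M\otimes\overline K_0)$. This is a subspace of the fibre of $\calE$ at $t=\tau$.

\begin{definition}\label{def-special}
Let $y\in(\calC-\calD)(\overline K_0)$ have reduction $z$ and parameter $\tau=t(y)$. We call $y$ \emph{special} if there is a $\varphi$-stable subspace $M\subset D_z$, of some dimension $q\geq1$, such that
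\begin{enumerate}
\item $M(\tau)\subset F^{i(q)}$;
\item the slope $b$ of $\wedge^qM$ is an integer, and $\wedge^qM(\tau)\subset F^b(\wedge^q\calE)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm-local}
Under Assumption \ref{assump} there is $\epsilon>0$ such that the following holds for $m\gg0$.
\begin{enumerate}
\item Every special point $y$ satisfies $v(t(y))\geq\epsilon$.
\item Only finitely many residue discs contain a special point.
\end{enumerate}
\end{theorem}

\subsection{Points near the boundary of a disc}
Let $M\subset D_z$ be $\varphi$-stable of dimension $q$, and put $i=i(q)$. Let $d(\tau)\in[0,\infty]$ be the least valuation of the image modulo $F^i$ of a primitive vector of $M(\tau)$. Call $(z,M,\tau)$ an \emph{approximate solution} if $d(\tau)>1/2$. Lemma \ref{lem-U}(1) gives
\begin{equation}\label{eq-rec}
M(\tau)=Q(\tau)\,\Delta\,U^\sigma(\tau^p)M^\sigma.
\end{equation}

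\begin{lemma}\label{lem-window}
Let $\eta>0$. There is no sequence of approximate solutions with $m\to\infty$, $v(\tau)\to0$ and $p\,v(\tau)\geq\eta$.
\end{lemma}
\begin{proof}
We may assume that $q$ is constant and $p\eta\geq4h$. Let $\lambda$ be a primitive generator of $\wedge^qM$, and put $w'=Q(0)\Delta U^\sigma(\tau^p)\lambda^\sigma$. By Lemma \ref{lem-U}(3), the $n$-th term of $U^\sigma(\tau^p)$ has valuation at least $n\eta/2$. Hence $v(w')\leq h$.

Fix $n_0$ with $n_0\eta/2\geq2h+1$. Truncating $U^\sigma$ in degree $n_0$ gives a vector $P$ of polynomials over $K_0$, of degree at most $n_0$, with
\begin{equation*}
v(w'-P(\tau^p))\geq h+1\geq v(w')+1.
\end{equation*}
Divide $w'$ by a coordinate of least valuation to obtain $w$. Modulo $p$, the coordinates of $w$ are values at $\tau^p$ of ratios of components of $P$, with a common denominator. Any two such ratios satisfy a non-zero polynomial over $K_0$ of degree at most $n_0$. We scale this polynomial to be primitive and reduce it modulo $p$.

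Put $n_m=\min(p,\lfloor1/(2v(\tau))\rfloor)$, which tends to infinity. By \eqref{eq-rec}, the vector $Q(\tau)Q(0)^{-1}w$ is a primitive generator of $\wedge^qM(\tau)$. Since $d(\tau)>1/2$, it lies in $\wedge^qF^i$ modulo $\tau^{n_m}$. By Lemma \ref{lem-U}(2), this contradicts Proposition \ref{prop-trans}, with $O$ the valuation ring of $\overline K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}(1)]
Apply Lemma \ref{lem-window} with $\eta=1$. There is $\epsilon>0$ such that, for $m\gg0$, no approximate solution has $1/p\leq v(\tau)\leq\epsilon$. We shrink $\epsilon$ so that $a\epsilon<1/2$, where $a$ bounds the orders of the Hasse invariants. Now apply the lemma with $\eta=\epsilon$ to exclude the range $\epsilon/p\leq v(\tau)\leq1/p$. So for $m\gg0$,
\begin{equation}\label{eq-window}
\text{no approximate solution has }\epsilon/p\leq v(\tau)\leq\epsilon.
\end{equation}

Suppose that $y$ is special and that $\tau_0=t(y)$ has $v(\tau_0)<\epsilon$. Extend $\sigma$ to an automorphism of $\overline K_0$ and put $\tau_{j+1}=\sigma^{-1}(\tau_j^p)$. Then \eqref{eq-rec} becomes
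\begin{equation*}
M(\tau_j)=Q(\tau_j)\,\Delta\,\sigma(M(\tau_{j+1})).
\end{equation*}
We claim that if $v(\tau_j)<\epsilon$ and $d(\tau_{j+1})\leq1/2$, then $d(\tau_j)<1/2$.

Split vectors into their parts of degree $<i$ and of degree $\geq i$. Take a primitive vector of $M(\tau_{j+1})$ whose first part has valuation at most $1/2$. Applying $p^{-i}\Delta\sigma$ to it gives a vector $(u',u'')$ with $v(u')\leq-1/2$ and $v(u'')\geq0$. The vector $Q(\tau_j)(u',u'')\in M(\tau_j)$ has valuation $v(u')$. Its first part is $Q'u'+Q''u''$, where $Q'$ and $Q''$ are blocks of $Q(\tau_j)$. Now $\det Q'$ is the value at $\tau_j$ of a series in $W[[t]]$ lifting a Hasse invariant. Hence $v(\det Q')\leq a\,v(\tau_j)<1/2$, and
\begin{equation*}
v(Q'u')<v(u')+1/2\leq0\leq v(Q''u'').
\end{equation*}
This proves the claim.

We have $d(\tau_0)=\infty$ and $v(\tau_j)=p^jv(\tau_0)$. Choose $j\geq0$ with $\epsilon/p\leq v(\tau_j)<\epsilon$. By the claim and induction, $d(\tau_j)>1/2$. This contradicts \eqref{eq-window}.
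\end{proof}

\subsection{Finiteness of the set of discs}
Take $m$ so large that part (1) holds, $p\epsilon>4h$ and $p>2h+1$. In this subsection we work with $\wedge^q\calE$ in a chart disjoint from $\calD$, and $Q$ refers to the lift $\sigma(x)=x^p$.

Let $y$ be a special point whose reduction $z$ lies in the chart. Choose a primitive generator $\lambda$ of $\wedge^qM$ with $\varphi\lambda=p^b\lambda$, and put $\lambda(t)=U(t)\lambda$. By part (1) and Lemma \ref{lem-U}(3), the vector $\lambda(y)$ is primitive and reduces to $\bar\lambda$. So $\bar\lambda$ is decomposable and lies in $\wedge^qF^{i(q)}$ and in $F^b$. Let $\mu$ be its component of degree $b$.

\begin{lemma}\label{lem-modp}
We have $\bar\lambda\in\Conj_b$, and the component of degree $b$ of $\bar Q^{-1}\bar\lambda$ is $\mu^{(p)}$. If $\theta\mu\neq0$, then there is $\delta\in\FF$ with
\begin{equation}\label{eq-delta}
\bar Q^{-1}\bar\lambda=\exp(-\delta\theta^{(p)})\mu^{(p)}.
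\end{equation}
\end{lemma}
\begin{proof}
At the Teichm\"uller point $t=0$, the equation $\varphi\lambda=p^b\lambda$ says that $Q^{-1}\lambda=p^{-b}\Delta\lambda^\sigma$. This gives the first statement.

Assume that $\theta\mu\neq0$. Since $\partial_x\lambda(t)=-B_0\lambda(t)$, some coordinate $f(t)=\sum c_nt^n$ of $\lambda(t)$ of degree $b-1$ has $v(c_1)=0$. For $n\geq2$ we have $v(c_n)+(n-1)\epsilon>0$ by Lemma \ref{lem-U}(3). So $f$ is injective on $\{v(t)\geq\epsilon\}$. It vanishes at $y$ by Definition \ref{def-special}(2). Thus $y$ is fixed by $\mathrm{Gal}(\overline K_0/K_0)$, and $y\in\calC(W)$.

Write $x(y)^p-x(y)^\sigma=p\delta$ with $\delta\in W$. Evaluating $\varphi\lambda=p^b\lambda$ at $y$ by Taylor's formula gives
\begin{equation*}
Q(y)^{-1}\lambda(y)=p^{-b}\Delta\sum_{n\geq0}\frac{(p\delta)^n}{n!}\bigl((\partial_x^n\lambda)(y)\bigr)^\sigma.
\end{equation*}
The vector $(\partial_x^n\lambda)(y)$ is integral and lies in $F^{b-n}$. Its component of degree $b-n$ reduces to $(-\theta)^n\mu$. A term with $n>2h$ has valuation at least $n-2h-v(n!)>0$. Reducing modulo $p$ gives \eqref{eq-delta}.
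\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}(2)]
Suppose that the statement fails for infinitely many $m$, and fix a large such $m$. The ordinary locus is non-empty by Assumption \ref{assump}(3). So there are infinitely many special points with distinct reductions in the ordinary locus of one chart disjoint from $\calD$, all with the same $q$ and $b$.

Over this ordinary locus, let $Z$ be the scheme of non-zero vectors $\bar\lambda\in F^b\cap\Conj_b$ satisfying the first statement of Lemma \ref{lem-modp}. On $F^b\cap\Conj_b$, taking the component of degree $b$ of $\bar\lambda$, or of $\bar Q^{-1}\bar\lambda$, is an isomorphism. So $Z$ is defined by an equation $\mu^{(p)}=J\mu$ with $J$ invertible, and $Z$ is finite \'etale over the ordinary locus.

Some connected component $Z_0$ contains infinitely many points coming from special points. On $Z_0$ the tautological section $\bar\lambda$ is therefore decomposable and lies in $\wedge^qF^{i(q)}$. We claim that at a suitable point of $Z_0$, with completed local ring $\FF[[t]]$,
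\begin{equation}\label{eq-curve}
U(t)^{-1}\bar\lambda\equiv P(\kappa)\pmod{t^p},
\end{equation}
where $\kappa\in\FF[[t]]$ and $P$ is a vector of polynomials over $\FF$ of degree at most $2h$.

Suppose first that $\theta\mu=0$ on $Z_0$. Then $\nabla_{\partial_x}\bar\lambda\in F^b$. By \eqref{eq-cartier} and $\partial_x\mu^{(p)}=0$, we also have $\nabla_{\partial_x}\bar\lambda\in\Conj_{b-1}$. Hence $\bar\lambda$ is horizontal, and \eqref{eq-curve} holds with $P$ constant.

Otherwise \eqref{eq-delta} holds at infinitely many points of $Z_0$. Its part of degree $b-1$ shows that the constants $\delta$ are, with finitely many exceptions, the values of one rational function $\delta$ on $Z_0$. So \eqref{eq-delta} holds identically. Choose a point $z_1$ where $\delta$ is regular. Modulo $t^p$, both $\theta^{(p)}$ and $\mu^{(p)}$ are constant. Choose $\alpha\in t\FF[t]$ with $\partial_x\alpha\equiv x^{p-1}$ modulo $t^{p-1}$. By \eqref{eq-cartier} and uniqueness in \eqref{eq-U},
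\begin{equation*}
\bar Q\exp(-\alpha\theta^{(p)})\equiv U\,\bar Q(z_1)\pmod{t^p}.
\end{equation*}
So \eqref{eq-curve} holds with $\kappa=\alpha-\delta$ and $P(T)=\bar Q(z_1)\exp(T\theta(z_1)^{(p)})\mu(z_1)^{(p)}$. This proves the claim.

Divide \eqref{eq-curve} by a coordinate which is a unit. We obtain the data of Proposition \ref{prop-trans}, with $O=\FF[[t]]$, $\tau=t$, $n_m=p$ and $n_0=2h$, for infinitely many $m$. This is a contradiction.
\end{proof}

\section{The Griffiths group in one-parameter families}
\subsection{The Abel--Jacobi extension}
Let $f\colon X\to S$ and $\zeta$ be as in the introduction, and let $V$ be a geometric quotient. In proving our theorems we may shrink $S$ and replace it by a finite \'etale cover. We may thus assume that $\zeta=\sum a_j\,\pi_*[Z_j]$. Here the $Z_j\to S$ are smooth and projective with connected fibres of dimension $d=\dim X_s-r$, and $\pi\colon Z=\bigsqcup Z_j\to X$ is a morphism over $S$.

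By semistable reduction, applied first to $X$ and then to the graph of $\pi$, we may assume that $\pi$ extends to proper models $\overline Z\to\overline X$ over the smooth compactification of $S$. These models have \'etale local equations $x_1\cdots x_l=t^n$ along the boundary. They are log smooth with reduced fibres.

Let $\rmH^*(X_s,Z_s)$ be the cohomology of the homotopy fibre of $\pi^*$. Poincar\'e duality gives an exact sequence
\begin{equation*}
0\to\rmH^{2r-1}(X_s)(r)\to\rmH^{2d+1}(X_s,Z_s)^\vee(-d)\to\bigoplus_j\QQ\to\rmH^{2r}(X_s)(r).
\end{equation*}
Pull it back along $1\mapsto(a_j)$ and push it out to $V$. The result is an extension
\begin{equation}\label{eq-ext}
0\to V\to E\to\QQ\to0
\end{equation}
in each cohomology theory. Up to sign, its Betti class is $[\zeta]$. Its $p$-adic \'etale class at a point $y$ is the image in $V_y$ of the Abel--Jacobi class of $\zeta|_{X_y}$; see \cite[\S9]{Ja}.

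The log de Rham cohomology sheaves of $\overline X$ and $\overline Z$ are the canonical extensions of the Gauss--Manin connections. Their Hodge spectral sequences degenerate and have locally free terms \cite{St}, \cite{IKN}. Kernels and images of morphisms of polarizable variations are direct summands. So \eqref{eq-ext} gives a strict exact sequence of filtered connections
\begin{equation}\label{eq-ext-dR}
0\to\calV\to\calE\to\calO_\calC\to0.
\end{equation}
We spread out all the varieties, models and correspondences over a ring $A$ as in \S\ref{charts}. We choose $A$ so that the local equations persist, and so that all the cohomology sheaves, kernels, cokernels and graded pieces involved are locally free. We then choose the $\iota_m$ as in \S\ref{frob}.

\subsection{The $p$-adic realization}
The next proposition collects what we need from $p$-adic Hodge theory.

\begin{proposition}\label{prop-real}
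For $m\gg0$ the following statements hold.
\begin{enumerate}
\item The log de Rham cohomology sheaves of $\overline X$ have Fontaine--Laffaille structures, and \eqref{eq-ext-dR} is a sequence of such structures.
\item Let $L/\QQ_p$ be finite, and let $y\in(\calC-\calD)(L)$ have reduction $z$. The representation $E_y$ of $\mathrm{Gal}(\overline L/L)$ is semistable. There is an isomorphism $D_{\mathrm{st}}(E_y)\otimes K_0\cong D_z$, defined over a finite unramified extension of $\QQ_p$ and compatible with \eqref{eq-ext-dR}. It carries
\begin{itemize}
\item the monodromy operator to a non-zero multiple of $N$;
\item Frobenius to $\exp(cN)\varphi$, for a constant $c$;
\item the comparison with de Rham cohomology to $U(t(y))\exp(c'N)$, for a constant $c'$.
\end{itemize}
\item For each $z$ there is at most one $e\in D_z$, defined over a finite unramified extension of $\QQ_p$, which lifts $1$ and satisfies $\varphi e=e$ and $Ne=0$.
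\end{enumerate}
\end{proposition}
\begin{proof}
(1) The models are of Cartier type. So log crystalline cohomology provides $\Phi$, functorially on the level of complexes, and $\Phi$ is an isomorphism after inverting $p$ \cite[\S2]{HK}.

Away from $\calD$ we use the theorem of Fontaine--Messing and Faltings \cite[Theorem 6.2]{Fa}. It says that if $p$ is large compared with the dimension, the de Rham cohomology of a smooth proper family with locally free Hodge cohomology has $\Phi=Q\Delta$ with $Q$ invertible. The divided Frobenius maps exist functorially on the filtered crystalline complexes. Hence $Q$ is integral for the relative cohomology as well. It is invertible there because it is block triangular with invertible diagonal blocks. Algebraic correspondences commute with $\Phi$, so the structure passes to $\calV$ and $\calE$.

Integrality of $Q$ and stability of subbundles under $\Phi$ can be checked on a dense open subset of the special fibre, so they extend across $\calD$. Finally $\det Q$ is invertible after inverting $p$ and is not divisible by $p$, so it is a unit.

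(2) Pull the models back along $y\colon\mathrm{Spec}\,\calO_L\to\calC$. They are smooth if $z\notin\calD$, and have local equations $x_1\cdots x_l=t(y)^n$ otherwise. The semistable comparison theorem identifies $D_{\mathrm{st}}$ of their \'etale cohomology with the Hyodo--Kato cohomology of their special fibres, filtered through the Hyodo--Kato isomorphism. See \cite{Ts}, and \cite[Theorem 9.5]{CK} for these local equations. The comparison is functorial on the level of complexes \cite{Be}, so it applies to the relative cohomology and to its subquotients.

Log crystalline cohomology commutes with base change. So the log $F$-isocrystal on $\calO_L/p$ defined by these models is the pull-back of ours. The Hyodo--Kato isomorphism is the unique Frobenius equivariant identification of that isocrystal with the constant one attached to its fibre at the log point, evaluated on $\calO_L$ \cite[\S1]{Be}. By \eqref{eq-U} and Lemma \ref{lem-U}(1), the matrix $U$ is such an identification on the whole residue disc. Hence the two agree, up to the choice of a generator of the log structure. Changing this choice rescales $N$ and introduces the factors $\exp(cN)$ and $\exp(c'N)$.

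(3) Suppose that two such vectors differ. Their difference is an eigenvector with eigenvalue $1$ for a linear power of Frobenius on $\ker N\subset\calV_z$. On the special fibre of $\calC-\calD$, the overconvergent $F$-isocrystal $\calV$ is pure of weight $-1$ \cite{KM}. This is a contradiction if $z\notin\calD$. If $z\in\calD$, Crew's theorem \cite[\S10]{Cr} says that the $j$-th graded piece of the monodromy filtration on $\calV_z$ is pure of weight $-1+j$. So $\ker N$ has weights at most $-1$, and we again have a contradiction.
\end{proof}

\begin{proposition}\label{prop-finite}
If $\calE$ satisfies Assumption \ref{assump}, then $\zeta|_{X_s}$ vanishes in $\Griff^r(X_s)_\QQ$ for only finitely many $s\in S(\CC)$.
\end{proposition}
\begin{proof}
Fix $m$ for which Theorem \ref{thm-local} and Proposition \ref{prop-real} hold. Extend $\iota_m$ to an isomorphism $\CC\cong\overline\QQ_p$. Let $y\in S(\overline\QQ_p)$ be a point where the cycle vanishes, with reduction $z$.

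There are a smooth projective curve $C'$, a divisor $\beta$ of degree $0$ on $C'$ and a correspondence $\Gamma\in\CH^r(C'\times X_y)_\QQ$ with $\zeta|_{X_y}=\Gamma_*\beta$. All of these are defined over a finite extension $L$ of $\QQ_p$. By functoriality of the Abel--Jacobi map, $E_y$ is a push-out of the Kummer extension
\begin{equation*}
0\to V_p(\mathrm{Jac}\,C')\to E_\beta\to\QQ_p\to0.
\end{equation*}
Let $E'\subset E_y$ be the image of $E_\beta$, and put $M=D_{\mathrm{st}}(E')\otimes K_0\subset D_z$. By Proposition \ref{prop-real}(2), the subspace $M$ is stable under $N$ and $\varphi$, and $M(t(y))=D_{\mathrm{dR}}(E')\otimes\overline K_0$.

The filtration of $D_{\mathrm{dR}}(E')$ has its jumps in $\{-1,0\}$. If $\dim M=1$, then $E'=\QQ_p$ and the only jump is $0$. So Definition \ref{def-special}(1) holds. Condition (2) of that definition is the equality of the Newton and Hodge numbers of the weakly admissible module $D_{\mathrm{st}}(E')$. Thus $y$ is special. By Theorem \ref{thm-local}, the point $z$ lies in a fixed finite set and $v(t(y))\geq\epsilon$.

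Kummer classes lie in the Bloch--Kato subspace $\rmH^1_e$ \cite[Example 3.11]{BK}. That is, $1$ lifts to $D_{\mathrm{cris}}(E_\beta)^{\varphi=1}$. So $M$ contains a vector $e$ as in Proposition \ref{prop-real}(3), and $e$ depends only on $z$. Hence $t(y)$ is a zero of the vector of power series
\begin{equation*}
U(t)e\bmod F^{-1}.
\end{equation*}
This vector is not identically zero. Indeed $U$ is generic by Lemma \ref{lem-generic} with $k=\overline K_0$, the orbit of $e$ under $G$ is $e+V$, and $\calV\not\subset F^{-1}$. A non-zero power series converging on the open disc has finitely many zeros with $v(t)\geq\epsilon$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-pencil}, \ref{thm-general} and \ref{thm-ceresa}}
\begin{proof}[Proof of Theorem \ref{thm-general}]
We check Assumption \ref{assump}. The standard representation of $G_0=\Sp(V)$ is fundamental. The kernel of $G\to G_0$ is a $G_0$-stable subspace of $V$, so it is $0$ or $V$. If it were $0$, then $G$ would be semisimple and \eqref{eq-ext} would split, contrary to $[\zeta]\neq0$. This proves (1).

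Hypothesis (2) of the theorem and Hodge symmetry give $F^{-1}\calV\neq\calV$. The corank of $F^0\calV$ is half the rank of $\calV$. If that rank were $2$, then $F^1\calV=F^0\calV$ would be a horizontal line, contrary to irreducibility. This proves (2).

Part (3) follows from Proposition \ref{prop-hasse} for $\calV$ and from Lemma \ref{lem-hasse-ops}. Now apply Proposition \ref{prop-finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ceresa}]
After a finite base change the family has a section. Take $X$ to be the relative Jacobian, $r=g-1$, and $\zeta$ the Ceresa cycle. Then $V$ is the cokernel of cup product with the $(g-2)$-th power of the polarization, from $R^1f_*\QQ(1)$ to $R^{2g-3}f_*\QQ(g-1)$. So it is a geometric quotient. It is the third fundamental representation of $\Sp_{2g}$ and has a non-zero part of type $(1,-2)$. Parts (1) and (2) of Assumption \ref{assump} follow as in the previous proof.

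Proposition \ref{prop-hasse} applies to the first de Rham cohomology $\calH$ of $X$. The system $\calV$ is a quotient of a twist of $\wedge^{2g-3}\calH$. So part (3) follows from Lemma \ref{lem-hasse-ops}, and Proposition \ref{prop-finite} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pencil}]
Let $\zeta$ be the pull-back of $\gamma$, and let $V$ have fibres $\rmH^{2r-1}(X_s)(r)/\rmH^{2r-1}(Y)(r)$. This geometric quotient is isomorphic to the vanishing cohomology. Its monodromy is Zariski dense in the symplectic group by the theorem of Kazhdan and Margulis \cite[5.10]{De}. Hypothesis (2) of Theorem \ref{thm-general} is (Lev).

The non-vanishing of $[\zeta]$ is the topological step of Griffiths' proof \cite[XVIII]{Ka}. We recall it, omitting twists. Let $\tilde f\colon\widetilde Y\to\PP^1$ be the total space of the pencil, and let $u\colon S\to\PP^1$ be the inclusion. Since $V\neq0$, the sheaves $R^j\tilde f_*\QQ$ are constant for $j\neq2r-1$, and $R^{2r-1}\tilde f_*\QQ=\rmH^{2r-1}(Y)\oplus u_*V$. So $[\zeta]$ is the Leray class of $\gamma$ in $\rmH^1(\PP^1,u_*V)\subset\rmH^1(S,V)$. If it vanished, the pull-back of $\gamma$ would be the product of the class of a fibre with a class from $\rmH^{2r-2}(Y)$. Pushing forward to $Y$, the class of $\gamma$ would be divisible by the hyperplane class. By the hard Lefschetz theorem this is impossible for a non-zero primitive class. Hence Theorem \ref{thm-general} applies.
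\end{proof}

\end{document}
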